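\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{algorithm}[lemma]{Algorithm}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\K}{\Bbbk}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Berkovich skeleta of curves in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a curve over $\Q$ given by a plane equation, and let $p$ be
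a prime.  We give an algorithm that computes the Berkovich skeleton of
$X$ at $p$, which is the metrized dual graph of its stable reduction,
together with the function fields of the components.  Apart from
factoring over finite fields, it runs in time polynomial in the degree
of the equation, the length of its coefficients, and $\log p$.  There
is no tameness hypothesis.  A field over which $X$ has stable
reduction can be too large to write down.  We show that each component
can nevertheless be reached over an extension of polynomial degree,
and that the components can be located from a single Wronskian.
\end{abstract}

\maketitle

\section{Introduction}

Many invariants of a curve over a $p$-adic field are read from its
stable reduction, or from the skeleton of its Berkovich
analytification.  In this paper we show that the skeleton can be
computed in polynomial time, for every curve and every prime.

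One source of this question is tropical geometry.  Chan and
Maclagan~\cite{CM} developed Gr\"obner bases over valued fields in
order to compute $p$-adic tropical varieties, motivated by the relation
of these to Berkovich spaces.  The tropicalization of a curve depends
on an embedding, however, and may collapse much of the skeleton.
Baker, Payne and Rabinoff~\cite{BPR16} proved that some embedding
collapses nothing, but their construction starts from a semistable
model.  The problem that remains is to pass from the equations of a
curve to its skeleton.

In principle this can be done by adjoining the $3$- or $4$-torsion of
the Jacobian and computing a regular model~\cite{DM}, but the field
involved can have exponential degree.  More explicit methods present
the curve as a cover of $\PP^1$.  When the cover is tame its branch
points determine a semistable model; see \cite{BW,DDMM,Helminck}.  When
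it is wild, components can lie far from all branch points
(Example~\ref{e:wild}).  Methods for finding them are known for covers
of degree $p$, beginning with the monodromy polynomial of Lehr and
Matignon; see \cite{LM,AW,GP,Ossen}.  We know of no earlier
polynomial-time algorithm for general curves, even for a fixed prime.

Our main result is Theorem~\ref{t:main}.  Given $p$ and an absolutely
irreducible $f\in\Z[t,y]$ defining a curve of genus at least two, we
compute the skeleton with its edge lengths, and an equation for the
residue curve at each vertex.  The time is polynomial in $\deg f$, the
length of the coefficients, and $\log p$, apart from factoring over
finite fields.  In particular one can decide in polynomial time whether
a curve, or its Jacobian, has potentially good reduction.  Vertices are
specified by algebraic numbers, and incidences by Galois orbits; see
Section~\ref{ss:conventions}.  The exponents are large, and we have not
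implemented the algorithm.

Section~\ref{s:skeleta} reduces the problem to finding certain discs in
$\PP^1$.  In Section~\ref{s:wronskians} we construct from a Wronskian a
polynomial, independent of $p$, that has a root very close to each of
these discs (Theorem~\ref{t:wronskian}).  In Section~\ref{s:bounds} we
show that each disc has a center of polynomial degree and a radius
whose valuation has polynomial denominator (Theorem~\ref{t:bounds}).
This lets us round the approximations to exact answers.  It also shows
that every node of the stable reduction of a genus $g$ curve over
$\Q_p$ has thickness at least $g^{-O(1)}$
(Corollary~\ref{c:thickness}).  The algorithm is given in
Section~\ref{s:algorithms}.

Several of the ingredients have a history.  The relation between
Weierstrass points and skeleta is the subject of Amini's
equidistribution theorem~\cite{Amini}.  We use an estimate of Dwork and
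Robba~\cite{DR} to obtain an effective substitute in residue
characteristic $p$.  The integers $\sigma$ below encode the slopes of
the different function of Cohen, Temkin and Trushin~\cite{CTT}.  The
use of torsion of order prime to $p$ goes back to \cite{DM}; here we
use one torsion class at a time.  The rounding step uses the
polynomials of Okutsu~\cite{Okutsu}, and our test for connectedness is
a $p$-adic relative of factoring by differential equations~\cite{Gao}.

\section{Skeleta}
\label{s:skeleta}

Let $K=\mathbb C_p$, with $\val(p)=1$, absolute value
$|a|=p^{-\val(a)}$, and residue field $\K$.  Let $f\in\Z[t,y]$ be
absolutely irreducible of total degree $d\geq2$.  After a linear change
of coordinates we may assume that $f$ is monic of degree $d$ in $y$.
Let $X$ be the smooth projective curve defined by $f$, and $g$ its
genus.  The map $t\colon X\to\PP^1$ has degree $d$.  If $H$ is the pole
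divisor of $t$, then the pole divisor of $y$ is at most $H$.  From
$g\leq(d-1)(d-2)/2$ we get
$$2g-2+2d\leq d^2,\qquad g+2d\leq d^2.$$

We use the same symbol for a curve and its Berkovich analytification
over $K$.  The point of $\PP^1$ given by the disc $D(a,s)=\{b:
\val(b-a)\geq s\}$ is denoted by $\zeta(a,s)$.  We call $s$ the
\emph{depth} of this point, and of any point of $X$ over it.  We write
$[a,\infty]$ for the path from $a$ to $\infty$ in $\PP^1$.

We recall some facts from \cite{BPR13,ABBR}.  A type~2 point $x\in X$
gives a valuation $\val_x$ on $K(X)$, whose residue field is the
function field of a smooth projective curve $C_x$ over $\K$, of genus
$g_x$.  A function $h\neq0$ has an initial form
$\inn_x(h)\in\K(C_x)^*/\K^*$, obtained by scaling $h$ to have valuation
zero and reducing.  We have $\deg\inn_x(h)\leq\deg h$.  Directions at
$x$ correspond to points of $C_x$, and the slope of $\val(h)$ in a
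direction is the order of $\inn_x(h)$ at that point.

If $x$ lies over $\zeta(a,s)$ we put $u_x=\inn_x(t-a)$ and $d_x=\deg
u_x$.  The $d_x$ in a fiber of $t$ sum to $d$.  A direction at $x$ is
\emph{outward} if it is a pole of $u_x$, and \emph{points to $a$} if it
is a zero of $u_x$.  Depth decreases in outward directions and
increases in all others.

Let $Z\subset X(K)$ be finite, with $2g-2+|Z|>0$.  The \emph{minimal
skeleton} $\Gamma_Z$ is the smallest connected subgraph of $X$
containing $Z$, all loops, and all points of positive genus.  Its
complement is a disjoint union of open discs.  Its \emph{vertices} are
the points with $g_x>0$ or valence $\nu(x)\geq3$, and
\begin{equation}\label{eq:euler}
\sum_{x\text{ a vertex}}(2g_x-2+\nu(x))=2g-2+|Z|.
\end{equation}
Each open edge is the skeleton of an open annulus or punctured disc in
$X\setminus Z$.  For $g\geq2$, \emph{the skeleton} of $X$ is
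$\Gamma_\emptyset$.  It is the dual graph of the stable reduction.  The
curves $C_x$ at its vertices are the normalized components, and the
edge lengths are the thicknesses of the nodes.

\begin{definition}
A type~2 point $x$ is \emph{simple} if $g_x=0$ and $x$ has exactly one
outward direction.  A type~2 point over $[a,\infty]$ is \emph{annular}
if it is simple and has exactly one direction pointing to $a$.
\end{definition}

\begin{example}\label{e:wild}
Let $p=2$, and consider the double cover $y^2=t^3+1$ of the $t$-line.
The substitution $y=1+2w$, $t=4^{1/3}u$ gives $w^2+w=u^3$, so there is
a point of genus one over $\zeta(0,2/3)$.  The disc $\val(t)>0$
contains no branch point.  Thus the discriminant does not locate the
nonsimple points.
\end{example}

\begin{lemma}\label{l:count}
\begin{enumerate}
\item At most $d^2$ type~2 points of $X$ are not simple.
\item For $a\in K$, at most $d^2$ type~2 points over $[a,\infty]$ are
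not annular.
\item Every segment of $[a,\infty]$ of length $\lambda$ contains an
open segment $I$ of length $\lambda/(d^2+1)$ for which $t^{-1}(I)$ is a
disjoint union of skeleta of open annuli on which $t-a$ is invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any finite set of nonsimple points, and let $G$ be the preimage of
the tree spanned by their images and $\infty$.  Let $o(x)\geq1$ be the
number of outward directions at a type~2 point $x\in G$.  Counting each
edge of $G$ at its deeper end gives
$$1-b_1(G)\leq\chi(G)=|t^{-1}(\infty)|+\sum_x(1-o(x)).$$
Since $b_1(G)+\sum g_x\leq g$, we get $\sum(g_x+o(x)-1)\leq g+d-1$.
This proves the first claim.

For the others, let $Z=t^{-1}\{a,\infty\}$.  They are clear if
$X\setminus Z\cong\mathbb G_m$.  Otherwise $t^{-1}[a,\infty]$ is
contained in $\Gamma_Z$, which has at most $d^2$ vertices by
\eqref{eq:euler}.  Every nonannular point is a vertex, and we choose
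$I$ to avoid the images of the vertices.
\end{proof}

On an annulus as in Lemma~\ref{l:count}(3) we always choose a
coordinate $z$ for which $\val(z)$ increases outward.  The dominant
term of the Laurent series of $t-a$ is then a multiple of $z^{-m}$ with
$1\leq m\leq d$, and the length of the annulus is $1/m$ times that of
$I$.  Suppose that $dt$ has no zero on the annulus.  Then $z\,dt/dz$
also has a dominant term, and we denote its exponent by $\sigma$.  As
$z\,dt/dz$ has no constant term, $\sigma\neq0$.

Let $\zeta(a,s)\in I$ have type~2, and let $Y$ be a connected component
of the preimage of the open disc $\val(t-a)>s$.  Each end of $Y$ lies
on one of these annuli.  Let $g(Y)=b_1(Y)+\sum_{x\in Y}g_x$.  If $dt$
has no zero on the annuli, the Riemann--Hurwitz formula for $Y$ is
\begin{equation}\label{eq:RH}
\deg\dv(dt|_Y)+\sum_{\text{ends}}\sigma=2g(Y)-2+\#\{\text{ends of }Y\}.
\end{equation}
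This is obtained by attaching a disc to each end and computing the
degree of the canonical bundle of the resulting proper curve; see also
\cite{CTT}.

\begin{lemma}\label{l:depth}
Put $\kappa=d(d^2+1)\log_2d$.  Suppose that every finite branch point
$b\neq a$ of $t$ has $|\val(b-a)|\leq s_0$.  Then every type~2 point
over $\zeta(a,s)$ with $|s|>s_0+\kappa$ is annular.
\end{lemma}

\begin{proof}
Replacing $t-a$ by its inverse if necessary, we may assume that
$s>s_0+\kappa$.  Suppose that $x$ lies over $\zeta(a,s)$ and is not
annular.  Choose $I$ between depths $s_0$ and $s$ by
Lemma~\ref{l:count}, and let $Y$ as above contain $x$.  Each annulus
over $I$ has length greater than $\log_2d$.  On its skeleton we have
$$0\leq\val(z\,dt/dz)-\val(t-a)\leq\val(m)\leq\log_2d.$$
The middle expression has integer slope $\sigma+m$, so $\sigma=-m$.
Let $k$ be the number of points of $Y$ over $a$.  The left side of
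\eqref{eq:RH} is then $-k$, so $2g(Y)-2+\#\{\text{ends}\}+k=0$.  But
this number is the sum of $2g_{x'}-2+\nu(x')$ over the vertices
$x'\in Y$ of $\Gamma_Z$, for $Z=t^{-1}\{a,\infty\}$.  It is positive
because $x$ is such a vertex.
\end{proof}

The next lemma says what we need to compute.

\begin{lemma}\label{l:tree}
Let $T\subset\PP^1$ be the tree spanned by $\infty$ and a nonempty
finite subset of $K$, and suppose that all nonsimple points lie over
$T$.  Let $S\subset T$ be a nonempty finite set of type~2 points that
contains the branch points of the tree $T$, and the images of the
nonannular points over $[a,\infty]$ for each leaf $a\in K$ of $T$.
\begin{enumerate}
\item Each component of $X\setminus t^{-1}(T)$ has one end, and has no
loops and no points of positive genus.  Thus $X$ retracts onto
$t^{-1}(T)$.
\item The preimage of each component of $T\setminus S$ is a disjoint
union of segments, and $t$ stretches each by the constant factor $d_x$.
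\item If $g\geq2$, the skeleton of $X$ is obtained from the preimage of
the convex hull of $S$ by repeatedly deleting leaves of genus zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be a component of $X\setminus t^{-1}(T)$.  A deepest point on a
loop in $Y$, or on a path joining two ends of $Y$, has two outward
directions.  It therefore has type~2 and is not simple, which is
impossible.  This proves (1).  At an annular point $u_x$ is the $d_x$th
power of a coordinate on $C_x$, which gives (2).  It follows that the
graph in (3) is connected and contains all loops and all points of
positive genus.
\end{proof}

\section{Wronskians}
\label{s:wronskians}

In this section we locate the nonsimple points approximately.  For
$n\geq1$ let $V_n$ be the span of the functions $t^iy^j$ with $0\leq
i<n$ and $0\leq j<d$.  It has dimension $r=nd$.  Its elements have pole
divisor at most $(n+d-2)H$, so
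\begin{equation}\label{eq:ratio}
\deg(h/h')\leq r+d^2-2d\qquad\text{for nonzero }h,h'\in V_n.
\end{equation}
Let $W$ be the Wronskian of the functions $t^iy^j$, formed with the
divided derivatives $\frac1{k!}\frac{d^k}{dt^k}$ for $0\leq k<r$.  It
is a nonzero element of $\Q(X)$.  Put $M=r(r-1)/2$, and let
$\Delta\in\Z[t]$ be the discriminant of $f$ with respect to $y$.
Implicit differentiation shows that $\Delta^{2M}W\in\Q[t,y]$, so its
characteristic polynomial over $\Q(t)$ has coefficients in $\Q[t]$.

\begin{definition}
The polynomial $R_n\in\Q[t]$ is the product of $\Delta$ and all nonzero
coefficients of this characteristic polynomial.
\end{definition}

Note that $R_n$ does not depend on $p$, and can be computed in time
polynomial in $n$, $d$, and the length of the coefficients of $f$.

\begin{theorem}\label{t:wronskian}
Let $n>d^2+1$, and put
$$\varepsilon_n=\frac{d^3(d^2+1)\log_2(nd+d^2)}{n-1-d^2}.$$
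If a nonsimple point lies over $\zeta(a,s)$, then $R_n$ has a root
$\alpha$ with $\val(\alpha-a)\geq s-\varepsilon_n$.
\end{theorem}

The difficulty is that the reduction of a Wronskian need not be the
Wronskian of the reductions, since the latter may vanish in
characteristic $p$.  We control this with the following theorem of
Dwork and Robba~\cite{DR}.  Let $h_1,\dots,h_r$ be linearly independent
analytic functions on an open unit disc, and let $\partial^{[k]}$ be
the $k$th divided derivative.  For $k\geq r$, define meromorphic
functions $G_{kj}$ by
$$\partial^{[k]}h_i=\sum_{j<r}G_{kj}\,\partial^{[j]}h_i
\qquad(1\leq i\leq r).$$
Then the Gauss norms of radius $\rho$ satisfy
\begin{equation}\label{eq:DR}
\limsup_{\rho\to1}|G_{kj}|_\rho\leq k^{r-1}.
\end{equation}

\begin{lemma}\label{l:annulus}
Let $n>d^2+1$.  Consider an annulus as in Lemma~\ref{l:count}(3) on
which $dt$ has no zero, $\sigma\geq1$, and $|W|$ is constant.  Its
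length is at most $d^2\log_2(r+d^2)/(n-1-d^2)$.
\end{lemma}

\begin{proof}
Let $x_s$ be the point of the skeleton of the annulus with $\val(z)=s$.
The Wronskian with respect to $z$ is $W_z=W\,(dt/dz)^M$.  Hence
$$w(s)=\val_{x_s}(z^MW_z)$$
is affine of slope $M\sigma\geq M$.

Expand the basis of $V_n$ in Laurent series in $z$.  For an $r$-element
set $J\subset\Z$, let $c_J$ be the corresponding minor of the matrix of
coefficients, and put
$$\psi(s)=\min_J\Bigl(\val(c_J)+s\sum_{j\in J}j\Bigr).$$
This function is continuous and piecewise affine.  A change of basis of
$V_n$ adds the same constant to $w$ and to $\psi$.

We first bound the slope of $\psi$.  Let $s$ be irrational, and let
$J=\{o_0<\dots<o_{r-1}\}$ attain the minimum.  Change basis so that the
submatrix indexed by $J$ is the identity.  By Cramer's rule the basis
elements then have dominant terms $z^{o_j}$ at $x_s$.  By
\eqref{eq:ratio} we have $o_{r-1}-o_0\leq r-1+d^2$, and so $o_j\leq
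o_0+j+d^2$.  The dominant exponent of any nonzero element of $V_n$ is
one of the $o_j$.  Since $(t-a)^{n-1}\in V_n$, we get
$o_0\leq-(n-1)$.  Thus the slope of $\psi$ is
$$\sum_jo_j\leq M-r(n-1-d^2).$$
So $w-\psi$ increases at a rate of at least $r(n-1-d^2)$.

It remains to show that for rational $s$ we have
\begin{equation}\label{eq:loss}
0\leq w(s)-\psi(s)\leq rd^2\log_2(r+d^2).
\end{equation}
Rescale $z$ so that $s=0$, and change basis as above so that
$\psi(0)=0$.  The basis now has integral Laurent coefficients and
linearly independent reductions.  Divided derivatives preserve
integrality, so $w(0)\geq0$.

The reductions span a space of Laurent polynomials containing $1$.  Let
$O$ be its set of vanishing orders at $z=1$.  By \eqref{eq:ratio} this
is an $r$-element subset of $\{0,\dots,r-1+d^2\}$.  The determinant
$W_O$ formed with the divided derivatives of orders in $O$ has a
reduction that does not vanish at $z=1$, so $|W_O(x_0)|=1$.  At most
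$d^2$ elements of $O$ are $r$ or larger, so $W_O/W_z$ is, up to sign, a
determinant of size at most $d^2$ in the functions $G_{kj}$.  Applying
\eqref{eq:DR} on the disc $|z-1|<1$ gives
$$1\leq(r+d^2)^{rd^2}\,|W_z(x_0)|.$$
This proves \eqref{eq:loss}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:wronskian}]
Let $x$ be a nonsimple point over $\zeta(a,s)$.  Suppose that for some
$s_0<s-\varepsilon_n$ the disc $\val(t-a)>s_0$ contains no root of
$R_n$.  Over this disc $dt$ has no zero.  The polynomial $\Delta$ and
the coefficients of the characteristic polynomial have constant
absolute value on the disc.  Thus $|W|$ takes finitely many values over
it, and so is locally constant.

Choose $I$ between depths $s_0$ and $s$ by Lemma~\ref{l:count}, and let
$Y$ be as in \eqref{eq:RH} with $x\in Y$.  Two outward paths that leave
$x$ in different directions either meet again in $Y$ or reach different
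ends.  Since $x$ is not simple, it follows that $g(Y)\geq1$ or that $Y$
has at least two ends.  So $\sum\sigma\geq0$ by \eqref{eq:RH}.  No
$\sigma$ is zero, so some annulus over $I$ has $\sigma\geq1$.  Its
length is greater than $\varepsilon_n/(d(d^2+1))$, which contradicts
Lemma~\ref{l:annulus}.
\end{proof}

\section{Degree Bounds}
\label{s:bounds}

An approximation to a disc determines the disc only if its arithmetic
complexity is bounded.  We cannot get a polynomial bound by passing to
a field of stable reduction, even in the tame case.

\begin{example}\label{e:large}
Let $m_1,\dots,m_k$ be the first $k\geq3$ odd primes, let $p>m_k$, and
consider the curve $y^2=\prod_{i=1}^k((t-i)^{m_i}-p)$.  There is a
point of genus $(m_i-1)/2$ over $\zeta(i,1/m_i)$, and inertia acts on
its residue curve through a group of order divisible by $m_i$.  A field
of stable reduction thus has degree at least $\prod m_i$, which is not
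bounded by a polynomial in $\sum m_i$.
\end{example}

We therefore treat one point at a time.  In this section $f$ may have
coefficients in $\Q_p$.  Let $\ell=2$ if $p$ is odd, and $\ell=3$ if
$p=2$.  For a finite set $Z\subset X(\overline\Q_p)$, let $\mathcal
H_Z$ be the group of $h\in\overline\Q_p(X)^*$ whose order at every
point outside $Z$ is divisible by $\ell$.

\begin{lemma}\label{l:kummer}
Let $x$ be a type~2 point.  Let $E$ be a nonempty set of directions at
$x$, each of which begins a path to $Z$ that does not return to $x$.
Then the image of $\mathcal H_Z$ under $\inn_x$ in the $\mathbb
F_\ell$-vector space $\K(C_x)^*/\K(C_x)^{*\ell}$ has dimension at least
$2g_x+|E|-1$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a skeleton of $X$, not necessarily minimal, containing
$x$ and $Z$.  For $h\in\mathcal H_Z$ the slopes of $\val(h)$ modulo
$\ell$ form a $1$-chain on $\Gamma$.  Its boundary is, up to sign,
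$\dv(h)$ modulo $\ell$.

The group $\mathcal H_\emptyset$ modulo $\ell$th powers is
$\Pic(X)[\ell]$.  The uniformization of the Jacobian describes this
group as follows; see \cite{BoL,BR}.  The slope map
$\Pic(X)[\ell]\to H_1(\Gamma,\mathbb F_\ell)$ is surjective, and its
kernel maps onto $\Pic(C_x)[\ell]$ under $\inn_x$.  This gives $2g_x$
independent classes with all orders divisible by $\ell$.

Since the Jacobian is $\ell$-divisible, every divisor of degree zero on
$Z$ is congruent modulo $\ell$ to the divisor of some $h\in\mathcal
H_Z$.  Hence every $1$-chain with boundary in $Z$ is the chain of
slopes of an element of $\mathcal H_Z$.  Apply this to the difference
of the paths beginning with $v,v'\in E$.  We get a class whose orders
modulo $\ell$ are $1$ at $v$, $-1$ at $v'$, and $0$ elsewhere.  This
gives $|E|-1$ further independent classes.
\end{proof}

We also need a bound on automorphism groups.  Let $C$ be a curve over
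$\K$ of genus $\gamma\leq d^2$, and let $E\subset C$ with $1\leq|E|\leq
2d$.  If $2\gamma+|E|\geq3$, then the group of automorphisms of $C$
preserving $E$ has order at most $A$, where $A=d^{O(1)}$ does not
depend on $p$.  Indeed the order is at most $|E|^3$ for $\gamma=0$, at
most $24|E|$ for $\gamma=1$, and $O(\gamma^4)$ for $\gamma\geq2$ by
\cite{Stichtenoth}.  If $\gamma=0$ and $|E|=2$ the group is infinite,
but its $p$-subgroups have order at most $2\leq A$.

\begin{theorem}\label{t:bounds}
\begin{enumerate}
\item If $x$ is not simple, then the disc corresponding to $t(x)$
contains a point of degree at most $3d^6A$ over $\Q_p$.
\item Let $a$ have degree $\delta$ over $\Q_p$.  If a nonannular type~2
point $x$ lies over $\zeta(a,s)$, then $s$ has denominator at most
$3d^5A\delta$.
\end{enumerate}
\end{theorem}

\begin{proof}
In case (1) let $F=\Q_p$, let $Z=t^{-1}(\infty)$, and let $E$ be the
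set of outward directions at $x$.  In case (2) let $F=\Q_p(a)$, let
$Z=t^{-1}\{a,\infty\}$, and let $E$ also include the directions
pointing to $a$.  Following paths of monotone depth shows that
Lemma~\ref{l:kummer} applies.  The image of $\mathcal H_Z$ has
dimension at least one in case (1), and at least two in case (2).

Let $I_x$ be the subgroup of the inertia group of $F$ that fixes $x$
and acts trivially on $C_x$.  Let $P_x$ be its intersection with the
wild inertia group, and let $F'\subset\overline\Q_p$ be the fixed field
of $P_x$.  By Lemma~\ref{l:count} the point $x$ has at most $d^2$
conjugates over $F$.  Thus $P_x$ has index at most $d^2A$ in the wild
inertia group.  In case (2), $I_x$ also has index at most $d^2A$ in the
inertia group.

We claim that every class in the image of $\mathcal H_Z$ is represented
by a function $h\in F'(X)$ with pole divisor at most $3dH$.  Any
representative is defined over a Galois extension of $F'$ whose degree
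$q$ is a power of $p$.  Its norm represents the $q$th power of the
class, because $P_x$ acts trivially on $C_x$.  As $q$ is invertible
modulo $\ell$, there is a representative $h_0\in\mathcal H_Z\cap
F'(X)$.  The divisor $B=\lfloor\dv(h_0)/\ell\rfloor$ is rational over
$F'$, and has degree at least $-2d$.  So $\deg(B+dH)\geq g$, and there
is a nonzero $h_1\in F'(X)$ with $\dv(h_1)\geq-B-dH$.  The function
$h=h_0h_1^\ell$ proves the claim.  Its characteristic polynomial over
$F'(t)$ has coefficients in $F'[t]$ of degree at most $3d^2$.

{\bf Case 1.}  Choose such an $h$ with $\inn_x(h)$ nonconstant, and let
$D$ be the disc corresponding to $\xi=t(x)$, of depth $s$.  If no
nonzero coefficient of the characteristic polynomial had a root in $D$,
they would all have constant initial forms at $\xi$.  Then $\inn_x(h)$
would be algebraic over $\K$, and hence constant.  So $D$ contains a
point $\beta$ of degree at most $3d^2$ over $F'$, and thus of degree at
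most $3d^4A$ over the maximal tame extension of $\Q_p$.

It remains to remove the tame extension.  Let $F_0$ be the fixed field
of the stabilizer of $D$, so $[F_0:\Q_p]\leq d^2$.  The minimal
polynomial $\mu$ of $\beta$ over the maximal tame extension of $F_0$
has degree $j\leq3d^4A$, and all its roots lie in $D$.  Its
coefficients lie in a finite tame Galois extension $F_1/F_0$.  By
tameness there is $c\in F_1$ with $\val(c)\geq0$ and trace one.  A
monic polynomial of degree $j$ has all its roots in $D$ if and only if
its valuation at $\xi$ is at least $js$.  This holds for every
conjugate of $\mu$, so it holds for the monic polynomial
$\operatorname{Tr}_{F_1/F_0}(c\mu)\in F_0[t]$.  Any root of this
polynomial is the required point.

{\bf Case 2.}  The group $\K(C_x)^*/\K^*$ is free abelian, so the
elements having a nonzero power in $\langle u_x\rangle$ form a cyclic
group.  We may therefore choose $h$ as in the claim with $\inn_x(h)$
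outside this group.  View the characteristic polynomial of $h$ as a
polynomial $G(t-a,h)$ in two variables.  The initial form of $G$ for
the weight $(s,\val_x(h))$ gives a relation between $u_x$ and
$\inn_x(h)$.  If its support lay on a line, some nontrivial monomial in
these two functions would be constant, contrary to the choice of $h$.

So $(s,\val_x(h))$ is a vertex of the tropical curve of $G$: three
terms with affinely independent exponents have the same weight.  The
exponents lie in a $3d^2\times d$ rectangle.  By Cramer's rule
$ks\in\val(F'^*)$ for some integer $0<k\leq3d^3$.

The fixed field of $I_x$ has value group $\frac1e\Z$ with $e\leq
d^2A\delta$.  The field $F'$ is its maximal tame extension, so
$\val(F'^*)=\frac1e\Z_{(p)}$.  Thus the $p$-part of the denominator of
$es$ divides $k$.  Finally, take $\pi\in\overline\Q_p$ with
$\val(\pi)=s$.  The group $I_x$ acts on the reduction of $(t-a)/\pi$ by
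a character whose order is the prime-to-$p$ part of the denominator of
$es$.  This action is trivial, so $s$ has denominator at most $ke$.
\end{proof}

\begin{corollary}\label{c:thickness}
There is an absolute constant $c$ with the following property.  For
every prime $p$ and every smooth projective geometrically connected
curve of genus $g\geq2$ over $\Q_p$, every node of the stable reduction
has thickness at least $g^{-c}$.
\end{corollary}

\begin{proof}
Choose a plane model of degree $d=O(g)$.  By Theorem~\ref{t:bounds} we
may take the tree $T$ of Lemma~\ref{l:tree} to be spanned by points of
degree $g^{O(1)}$, and the depths of the points of $S$ to have
denominators $g^{O(1)}$.  Distinct points of $S$ are then at distance
at least $g^{-O(1)}$.  The vertices of the skeleton lie over $S$, and
$t$ stretches lengths by at most $d$.
\end{proof}

By Theorem~\ref{t:bounds} there is an integer $N=d^{O(1)}$ such that
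every nonsimple point lies over some $\zeta(\beta,s)$ for which both
the degree of $\beta$ over $\Q_p$ and the denominator of $s$ are at
most $N$.  We now show how to recover such a disc from a nearby point.

\begin{lemma}\label{l:round}
Let $D=D(\beta,s)$, where $\beta$ has degree at most $N$ over $\Q_p$
and $s$ has denominator at most $N$.  Let $\alpha\in\overline\Q_p$
satisfy $s-N^{-3}<\val(\alpha-\beta)<s$.  For $1\leq
j<[\Q_p(\alpha):\Q_p]$, let $\phi_j\in\Q_p[t]$ be a monic polynomial of
degree $j$ for which $\val(\phi_j(\alpha))$ is maximal.  Then some
$\phi_j$ has a root in $D$.
\end{lemma}

\begin{proof}
Put $\xi=\zeta(\beta,s)$.  We may assume that $\beta$ has the least
degree $j$ of any point of $D$.  Let $\mu$ be its minimal polynomial.
If $\gamma\notin D$ has degree at most $N$, then $\val(\gamma-\beta)$
has denominator at most $N^2$, so
\begin{equation}\label{eq:gap}
\val(\gamma-\beta)\leq s-N^{-3}.
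\end{equation}
In particular $\alpha$ has degree greater than $N$, so $\phi_j$ is
defined.

Suppose that $\phi_j$ has no root in $D$.  Applying \eqref{eq:gap} to
its roots gives
$$\val_\xi(\phi_j)=\val(\phi_j(\alpha))\geq\val(\mu(\alpha))
>\val_\xi(\mu)-N^{-2}.$$
The values of $\val_\xi$ on $\Q_p[t]\setminus\{0\}$ lie in
$\val(\Q_p(\beta)^*)+\Z s$, whose elements are at least $N^{-2}$ apart.
Hence $\val_\xi(\phi_j)\geq\val_\xi(\mu)$.  The nonzero polynomial
$\mu-\phi_j$ has degree less than $j$, so it has no root in $D$ either.
Thus $\mu$ is a sum of two polynomials that have constant initial forms
at $\xi$ and valuation at least $\val_\xi(\mu)$.  So $\inn_\xi(\mu)$ is
constant, which contradicts $\mu(\beta)=0$.
\end{proof}

\section{Algorithms}
\label{s:algorithms}

\subsection{Conventions}\label{ss:conventions}

From now on \emph{polynomial} means polynomial in $d$, the length of
the coefficients of $f$, and $\log p$.  We allow calls to a routine for
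factoring over finite fields.  A polynomial-time algorithm in this
sense gives a Las Vegas algorithm with polynomial expected time, and a
deterministic one if $\log p$ is replaced by $p$.

A finite extension of $\Q_p$ is given as the completion of a number
field at a prime.  Factorizations over number fields, composita of
boundedly many fields, $p$-maximal orders, primes, valuations and
residue fields can all be computed in polynomial time; see
\cite{Lenstra,BuL}.  So can the genus of a function field over a finite
field; see \cite{Chistov,Hess}.

We also use linear algebra over a valued field $L$.  Give $L^m$ the
valuation $\min_i(\val(c_i)+w_i)$.  Gaussian elimination, with a pivot
of least weighted valuation at each step, finds an orthogonal basis of
any subspace.  This is the computation of a Gr\"obner basis in the
sense of \cite{CM} for an ideal of linear forms.  All entries that
occur are ratios of minors, and the basis stays orthogonal over any
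valued extension of $L$.  A finite extension of a $p$-adic field $L$
has an orthogonal basis over $L$, given by a residue basis and powers
of a uniformizer.  The same method therefore applies to $L$-subspaces
of direct sums of such extensions.

Let $\mathcal G=\Gal(\overline\Q_p/\Q_p)$.  We specify a finite simple
metric graph with an action of $\mathcal G$ as follows.  We give a
finite $\mathcal G$-set $\mathcal P$ of tuples of algebraic numbers,
listed by orbits, which maps equivariantly onto the vertices.  For each
orbit on $\mathcal P\times\mathcal P$ we say whether the two vertices
are equal, are joined by an edge, or neither, and we give the length of
any edge.  The orbits of vertices and of edges, their sizes, and all
valences are then found by counting.

\subsection{Finding the tree}

\begin{algorithm}\label{a:tree}
\hspace{1cm}\\
\noindent {\bf Input: } The polynomial $f$ and the prime $p$.

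\noindent {\bf Output: } A multiple $R\in\Q[t]$ of $\Delta$, and a
$\mathcal G$-stable set $S$ of polynomial size.  The set $S$ and the
tree $T$ spanned by $\infty$ and the roots of $R$ satisfy the
hypotheses of Lemma~\ref{l:tree}.

\begin{enumerate}
\item Choose $n=d^{O(1)}$ with $\varepsilon_n<N^{-3}$, and compute
$R_n$.
\item For each $\mathcal G$-orbit of roots $\alpha$ of $R_n$, compute
polynomials $\phi_j\in\Q[t]$ as in Lemma~\ref{l:round}.  Let $R$ be the
product of $R_n$ and all of these.
\item Let $s_0\geq0$ bound $|\val(a-b)|$ for distinct roots $a,b$ of
$R$.  Let $S$ consist of all $\zeta(a,s)$ for which $R(a)=0$, $|s|\leq
s_0+\kappa$, and $s$ has denominator at most $3d^5A(\deg R)^2$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of correctness]
By Theorem~\ref{t:wronskian} and Lemma~\ref{l:round}, the disc below
any nonsimple point contains a root of $R$.  So all nonsimple points
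lie over $T$.  The set $S$ contains the branch points of the tree $T$,
and it contains the images of the nonannular points by
Lemma~\ref{l:depth} and Theorem~\ref{t:bounds}(2).

The $\phi_j$ are found by orthogonalizing $1,\alpha,\alpha^2,\dots$ in
$\Q_p(\alpha)$.  After scaling $\alpha$ to be integral, the valuations
that occur are bounded in terms of the discriminant of its minimal
polynomial.  Thus polynomial precision suffices, and the coefficients
of the $\phi_j$ can be taken to be rational of polynomial length.
Finally $s_0$ is polynomial, by the discriminant bound for the
squarefree part of $R$.
\end{proof}

\subsection{Connected components}

Let $S'$ consist of $S$ and the midpoints of the bounded components of
$T\setminus S$.  Distinct points of $S'$ are at least an inverse
polynomial distance apart.

Fix $\xi=\zeta(a,s)\in S'$ with $R(a)=0$.  A \emph{test point} at $\xi$
is an algebraic point $P\in X$ with $t(P)=a+p^sc$, where
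$\val(c)=0$ and the residue disc $\val(t-t(P))>s$ contains no root of
$R$.  By Lemma~\ref{l:tree}, $P$ retracts to a point $x(P)$ over $\xi$.
Each $x$ over $\xi$ equals $x(P)$ for exactly $d_x$ of the $d$ points
$P$ with a given such value of $t$.  At most $\deg R$ residues of $c$
are excluded.  We can therefore produce test points of polynomial size
in any polynomial number of different residue discs.

\begin{proposition}\label{p:connect}
Let $J$ be a point of $S'$, or a segment joining adjacent points of
$S'$.  Given test points $P,Q$ at endpoints of $J$, one can decide in
polynomial time whether $x(P)$ and $x(Q)$ lie in the same connected
component of $t^{-1}(J)$.
\end{proposition}

\begin{proof}
Choose a root $a$ of $R$ with $J\subset[a,\infty]$.  Let
$U_0\subset\PP^1$ be the preimage of $J$ under the retraction to $T$.
For an integer $k$ to be chosen later, consider the functions
$$h=R^{-k}\sum_{i\leq k(\deg R+1),\ j<d}c_{ij}(t-a)^iy^j,
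\qquad c_{ij}\in K.$$
Write $dh/dt=\sum_{j<d}b_j(t)y^j$.  Since $\Delta$ divides $R$, each
$R^{k+1}b_j$ is a polynomial, and its coefficients are linear in the
$c_{ij}$.  Call $h$ \emph{flat} if $\val(b_j)\geq B$ for all $j$ at the
endpoints of $J$.  On $J$ the function $\val(R)$ is affine and
$\val(R^{k+1}b_j)$ is concave, and $R$ has no root in $U_0$.  So for
flat $h$ we have $\val(b_j)\geq B$ on all of $U_0$.  We can thus choose
$B$, equal to a polynomial plus $O(\log k)$, so that a flat $h$
satisfies
\begin{equation}\label{eq:flat}
\deg(h)\,|(dh/dt)(x)|\,p^{-s}<1
\end{equation}
at each type~2 point $x$ over $U_0$, where $s$ is the depth of $x$.  We
claim that, for a suitable polynomial $k$, the points $x(P)$ and $x(Q)$
lie in different components if and only if some flat $h$ has
$h(Q)-h(P)=1$.

Suppose that they lie in the same component and that $h(Q)-h(P)=1$.
There is a path from $P$ to $Q$ over $U_0$.  Its image under $h$ passes
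through $\zeta(h(P),0)$, say at the type~2 point $x$ of depth $s$.  Let
$z$ be a coordinate on a general open unit disc attached at $x$.  Then
$h$ maps this disc onto an open unit disc with some degree $m\leq\deg
h$.  The coefficient of $z^m$ in $h$ is thus a unit, so
$|(dh/dz)(x)|\geq|m|\geq1/\deg h$.  Since $|(dt/dz)(x)|\leq p^{-s}$,
inequality \eqref{eq:flat} fails, and $h$ is not flat.

Suppose now that they lie in different components.  Let $\eta$ be the
least distance between points of $S'$.  Let $U\subset\PP^1$ be the
preimage under the retraction of the open $\eta$-neighborhood of $J$ in
$T$.  By Lemma~\ref{l:tree}, $P$ and $Q$ lie in different components of
$t^{-1}(U)$.  Since $\Delta$ has no root in $U$, the characteristic
function of the component of $Q$ has the form $\sum_{j<d}e_j(t)y^j$
with $e_j$ analytic on $U$.  By Lagrange interpolation in the roots of
$f(t,\cdot)$ we have $|e_j|\leq p^{B_0}$ on $U$, with $B_0$ polynomial.

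The set $U$ is an open disc with finitely many closed discs removed,
each containing a root of $R$.  Truncate the Mittag-Leffler expansions
of the $e_j$, centered at these roots, at order $k$.  This gives a
function $h$ of the form above, whose coefficients differ from the
$e_j$ by at most $p^{B_0-k\eta}$ on $U_0$.  The characteristic function
has derivative zero.  Hence $\val(b_j)\geq k\eta-B_1$ at the endpoints
of $J$, with $B_1$ polynomial and independent of $k$.  For a
sufficiently large polynomial $k$, the function $h$ is flat and
$h(Q)-h(P)$ is a unit.  Dividing by this unit proves the claim.

The condition in the claim consists of one linear equation and
polynomially many lower bounds on valuations of linear forms.  Its
coefficients lie in the number field generated by $a$, $P$ and $Q$.  It
is decided by Gaussian elimination.
\end{proof}

\subsection{Residue curves}

The residue curve of a point over a finite extension of $\Q_p$ can be
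smaller than $C_x$.  We adjoin enough to make the difference purely
inseparable, and then correct for it by a power of Frobenius.

\begin{proposition}\label{p:curve}
Given a test point $P_0$, one can compute in polynomial time a plane
equation over a finite field for $C_x$, where $x=x(P_0)$.
\end{proposition}

\begin{proof}
Let $x$ lie over $\zeta(a,s)$.  Proposition~\ref{p:connect} lets us
compute $d_x$, and find polynomially many test points $P$ with $x(P)=x$
in different residue discs.  Choose one of them.  Let $L$ be a $p$-adic
field of polynomial degree over which $a$, $p^s$, $P_0$ and $P$ are
defined, enlarged by an unramified extension so that its residue field
$k_L$ has at least a suitable polynomial number of elements.  Let $u$
be the reduction of $(t-a)/p^s$.  Let $F_L$ be the residue field of
$\val_x$ on $L(X)$, and put $F=F_L\K\subset\K(C_x)$.

The Galois group of $L$ fixes $x$.  So $k_L$ is algebraically closed in
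$F_L$, and $\K(C_x)/F$ is a normal extension whose automorphism group
is the image of the inertia group of $L$.  Let $e$ be the index of
$\val(L^*)$ in $\val_x(L(X)^*)$.  As $x$ is fixed, the local degree of
$L(X)/L(t)$ at $\val_x$ is $d_x$.  The fundamental inequality
$e[F_L:k_L(u)]\leq d_x$ therefore gives
\begin{equation}\label{eq:fund}
e\leq[\K(C_x):F]\leq d.
\end{equation}

We first compute $F$.  Let $V$ be the $L$-span of the monomials
defining $V_{d+1}$, so $r=d^2+d$.  A nonzero $h\in V$ has fewer than
$r+d^2$ zeros.  Hence $\val_x(h)=\min_i\val(h(P_i))$ for any $r+d^2$
test points $P_i$ with $x(P_i)=x$ in different residue discs.  We can
thus compute an orthogonal basis of $V$ for $\val_x$.  Polynomial
precision suffices: $h$ is determined by its first $r+d^2$ Taylor
coefficients at $P_0$, so $\val_x(h)$ is within a polynomial of the
least valuation of a coefficient of $h$.

The valuations of some $m\geq r/e$ basis elements are congruent modulo
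$\val(L^*)$.  Scale these to elements $h_1,\dots,h_m$ of equal
valuation, and let $F'\subset F$ be generated over $\K(u)$ by the
reductions of the $h_i/h_1$.  These reductions are linearly independent
over $k_L$, and so over $\K$.  Their span has $m$ different vanishing
orders at any place of $F'$, so some ratio of two of its elements has
degree at least $m-1$ in $F'$.  If $F'\neq F$, then
\eqref{eq:fund} and \eqref{eq:ratio} give
$$2(r-d)\leq2e(m-1)\leq[\K(C_x):F'](m-1)\leq r+d^2-2d.$$
This contradicts $r>d^2$, so $F'=F$.

For all but polynomially many residues of a unit $\lambda\in L$, the
reduction $\bar h$ of $h=\sum_i\lambda^ih_i/h_1$ generates $F$ over
$\K(u)$.  Indeed, since $[F:F^p]=p$, it suffices that $\bar h$ separate
the embeddings of $F$ over $\K(u)$, and that $u$ and $\bar h$ not both
lie in $F^p$.  A resultant gives an equation relating $(t-a)/p^s$ and
$h$.  The equation relating $u$ and $\bar h$ is an irreducible factor
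of its initial form.  It is the unique factor that vanishes at the
reductions of all but polynomially many test points with $x(P)=x$ in
different residue discs, so we can identify it.  Trying polynomially
many $\lambda$ and keeping an equation of largest degree in $\bar h$,
we obtain a plane equation for $F$.

It remains to choose $P$.  The inertia group of $L$ fixes $u$ and the
point $v\in C_x$ corresponding to the direction of $P$.  It therefore
acts trivially on $C_x$, unless $v$ is a ramification point of the
separable part of $u\colon C_x\to\PP^1$.  There are at most
$2g-2+2d\leq d^2$ such points.  We try $d^2+1$ test points $P$ in
different residue discs, and keep one for which $F/\K(u)$ has the
largest separable degree.  Then $\K(C_x)/F$ is purely inseparable, so
$F=\K(C_x)^q$ with $q=d_x/[F:\K(u)]$.  Taking $q$th roots of the
coefficients of the equation for $F$ gives an equation for $C_x$.
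\end{proof}

\subsection{The skeleton}

\begin{theorem}\label{t:main}
Let $f\in\Z[t,y]$ be absolutely irreducible of degree $d$, with
coefficients of absolute value at most $C$, defining a curve $X$ of
genus at least two.  Let $p$ be any prime.  The following can be
computed in time polynomial in $d$, $\log C$ and $\log p$, using a
routine for factoring over finite fields:
\begin{enumerate}
\item a subdivision of the skeleton of $X$ over $\mathbb C_p$, as a
metric graph with Galois action;
\item for a representative $x$ of each orbit of vertices, the genus and
a plane equation of the residue curve $C_x$.
\end{enumerate}
\end{theorem}

\begin{proof}
Run Algorithm~\ref{a:tree}.  Choose a $\mathcal G$-stable set $\mathcal
P$ of polynomially many test points that contains a full fiber of $t$
at each point of $S'$.  The map $P\mapsto x(P)$ sends $\mathcal P$ onto
$t^{-1}(S')$.  Apply Proposition~\ref{p:connect} to each orbit of pairs
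at the same point of $S'$.  This decides equality of vertices, and
gives the degrees $d_x$.

Next apply it to pairs at adjacent points of $S'$.  The segment $J$
between such points joins a point of $S$ to a midpoint.  By
Lemma~\ref{l:tree}(2), each component of $t^{-1}(J)$ is a star whose
center lies over $S$.  So the proposition decides adjacency.  The edge
ending at a point $x$ over the midpoint has $1/d_x$ times the length of
$J$.

We have now computed the preimage of the convex hull of $S$.
Proposition~\ref{p:curve} gives its residue curves, and thus their
genera.  By Lemma~\ref{l:tree}(3), repeatedly deleting orbits of leaves
of genus zero leaves the skeleton.
\end{proof}

\begin{corollary}
Within the same time bound one can compute the toric rank of the
semistable reduction of the Jacobian of $X$ at $p$, and decide whether
$X$, or its Jacobian, has potentially good reduction at $p$.
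\end{corollary}

\begin{proof}
The toric rank is $g-\sum_xg_x$, and the Jacobian has potentially good
reduction exactly when this is zero.  The curve has potentially good
reduction exactly when some $g_x$ equals $g$.
\end{proof}

\begin{remark}
The algorithm never forms a field over which all the test points are
defined, and Example~\ref{e:large} shows that it cannot afford to.  For
this reason incidences are given by Galois orbits.  To write them as an
adjacency matrix on numbered vertices, one would need a consistent
numbering of the roots of a $p$-adic polynomial.  We do not know
whether this can be done in polynomial time.
\end{remark}

\end{document}
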